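\documentclass{amsart}
\usepackage{amssymb,enumitem,mathtools}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Elo}{E_{\mathrm{lo}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Maj}{Maj}

\newenvironment{enumerate-(i)}{\begin{enumerate}[label={\upshape (\roman*)}, leftmargin=2pc]}{\end{enumerate}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Universal equivalence relations on conull sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
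We prove that for every countable Borel equivalence relation and every Borel probability measure, there is an invariant conull set on which the relation is not even weakly universal. Thus no strongly universal relation exists. This answers a question of Thomas, who had derived the same conclusion from Martin's conjecture. We also construct a measure universal relation that is not universal, and we prove the first part of Martin's conjecture for Borel functions that are countable-to-one on a cone. The proofs store an arbitrary real in a wreath product and recover it by majority votes over a commuting action with spectral gap.
\end{abstract}

\maketitle

\section{Introduction}

An equivalence relation \(E\) on a standard Borel space \(Y\) is \emph{countable Borel} if it is Borel in \(Y\times Y\) and has countable classes. Let \(E\) and \(F\) be two such relations. A \emph{homomorphism} from \(E\) to \(F\) is a Borel map \(f\) between the underlying spaces such that
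\[
y\mathbin{E}y'\implies f(y)\mathbin{F}f(y').
\]
It is a \emph{reduction} if the converse implication holds too, and a \emph{weak reduction} if it is countable-to-one. Every reduction is a weak reduction. We call \(F\) \emph{universal} if every countable Borel equivalence relation admits a reduction to \(F\), and \emph{weakly universal} if every one admits a weak reduction to \(F\).

The basic universal relation is the orbit relation \(E(\FF_2,2)\) of the shift action of the free group \(\FF_2\) on \(2^{\FF_2}\) \cite[Proposition~1.8]{DJK}. Other examples are isomorphism of finitely generated groups \cite{TV} and, by a theorem of Calderoni and Clay \cite{CC}, the conjugacy relation \(\Elo(\FF_n)\) on the space of left-orderings of \(\FF_n\) for \(n\geq 2\).

Most proofs that one countable Borel equivalence relation does not reduce to another use ergodic theory, as in the work of Adams and Kechris \cite{AK}. Such proofs ignore null sets, so one would like to know whether a measure can detect universality. Thomas \cite{ThoPopa} called a relation with an invariant ergodic probability measure \emph{strongly universal} if its restriction to every conull Borel set is universal, and asked whether such a relation exists. He later showed that Martin's conjecture on the Turing degrees implies a negative answer \cite{ThoMC}. Without that conjecture, Marks, Slaman and Steel \cite{MSS} proved that a universal relation is always universal on some null set, which leaves open what happens on the conull ones. Marks \cite{Marks} obtained a negative answer for the more restrictive notion of uniform universality.

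We answer Thomas's question in ZFC. The measure does not need to be invariant.

\begin{theorem}\label{thm:conull}
Let \(E\) be a countable Borel equivalence relation on \(Y\), and let \(\nu\) be a Borel probability measure on \(Y\). There is an \(E\)-invariant Borel set \(C\) with \(\nu(C)=1\) such that \(E{\restriction}C\) is not weakly universal. In particular, there is no strongly universal countable Borel equivalence relation.
\end{theorem}

One may also place the measure on the source of the reduction. Following Marks \cite{Marks}, we say that \(F\) is \emph{measure universal} if, for every countable Borel equivalence relation \(E\) and every Borel probability measure on its space, the restriction of \(E\) to some invariant conull Borel set reduces to \(F\). Marks found measure universal relations that are not uniformly universal. To our knowledge, none has been shown to be non-universal.

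\begin{theorem}\label{thm:measure}
There is a measure universal countable Borel equivalence relation that is not weakly universal.
\end{theorem}

Our method also establishes a case of Martin's conjecture itself. Write \(\leq_T\) and \(\equiv_T\) for Turing reducibility and Turing equivalence on \(2^\NN\), whose elements we call reals. The \emph{cone} above \(b\) is \(\{w: w\geq_T b\}\). A function \(f\colon 2^\NN\to 2^\NN\) is \emph{Turing invariant} if \(w\equiv_T w'\) implies \(f(w)\equiv_T f(w')\). For Borel functions, the first part of Martin's conjecture says that a Turing invariant \(f\) either has constant Turing degree on a cone or satisfies \(f(w)\geq_T w\) on a cone; see \cite{MSS} for a survey.

Slaman and Steel \cite{SS} proved the first part for uniformly invariant functions and for functions with \(f(w)\leq_T w\). Lutz and Siskind \cite{LS} proved it for order-preserving functions and, under determinacy, for functions that eventually compute each fixed real. The next theorem assumes no uniformity, monotonicity or bound on \(f\). It applies, for example, whenever \(f\) induces an injection on the degrees.

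\begin{theorem}\label{thm:martin}
Let \(f\colon 2^\NN\to 2^\NN\) be Borel and Turing invariant. Then \(f(w)\geq_T w\) on some cone if and only if \(f\) is countable-to-one on some cone.
\end{theorem}

Our coding resembles the one that Calderoni and Clay use to prove universality of \(\Elo(\FF_2)\) \cite[Sections~3 and~4]{CC}. They write an arbitrary set into a wreath product by making a binary choice at each coordinate, and then pull the result back along a surjection from a free group. In Section~\ref{sec:test} we take the same two steps, choosing a permutation at each coordinate where they choose an ordering. This gives, for each \(A\subseteq\NN\), a measure-preserving action of one fixed finitely generated group in which a fixed word \(w_n\) acts nontrivially exactly when \(n\in A\).

Section~\ref{sec:decode} shows that \(A\) can be read back from almost every value of any weak reduction of this action to \(\equiv_T\). This would be easy if each generator were implemented by a single Turing functional, as in the uniform setting of \cite{SS,Marks}. In general such a functional works only off a set of small measure, and the errors accumulate along long words. We remove them by majority votes over a commuting group. The voting is modelled on the self-correction of Blum, Luby and Rubinfeld \cite{BLR} and on the decoding of expander codes \cite{SipSpi}. The use of a commuting group with spectral gap is borrowed from Popa's superrigidity argument \cite{Popa}. The three theorems are deduced in Section~\ref{sec:proofs}, where we also determine the sets of Turing degrees on which \(\Elo(\FF_n)\) remains universal.

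\section{Generating test relations}\label{sec:test}

Let \(I=\ZZ\times\{0,1,2\}\), and call \(\{n\}\times\{0,1,2\}\) the \(n\)-th \emph{fibre}. The unrestricted wreath product \(\Sym(3)^{\ZZ}\rtimes\ZZ\) acts on \(I\). Given \(A\subseteq\NN\), we single out three of its elements:
\begin{itemize}
\item \(t\) is the translation \((n,i)\mapsto(n+1,i)\);
\item \(v\) acts as \((0\;1)\) on the \(0\)-th fibre and trivially on the others;
\item \(u_A\) acts as \((1\;2)\) on the \(n\)-th fibre if \(n\in A\), and trivially otherwise.
\end{itemize}
Let \(\FF_3\) be free on \(p,q,r\). Define \(\pi_A\colon\FF_3\to\Sym(I)\) by \(p\mapsto t\), \(q\mapsto v\) and \(r\mapsto u_A\), and put
\[
w_n=[\,p^nqp^{-n},\,r\,]\qquad(n\in\NN).
\]
The permutation \(t^nvt^{-n}\) is the transposition \((0\;1)\) of the \(n\)-th fibre. Hence \(\pi_A(w_n)\) is a \(3\)-cycle on that fibre if \(n\in A\), and is the identity if \(n\notin A\). Isolating a coordinate by a commutator in this way goes back to Neumann and Neumann \cite{NN}.

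\begin{definition}
Let \(\Lambda\) be the free group of rank \(512\), let \(S\) consist of its free generators and their inverses, and set \(\Gamma=\FF_3\times\Lambda\). Let \(X=2^{I\times\Lambda}\), with the uniform product measure \(\mu\). For \(A\subseteq\NN\), let \(\Gamma\) act on \(I\times\Lambda\) by
\[
(\gamma,\lambda)\cdot(i,\lambda')=(\pi_A(\gamma)i,\lambda\lambda'),
\]
and on \(X\) by permuting coordinates. We write \(X_A\) for this measure-preserving \(\Gamma\)-space and \(R_A\) for its orbit equivalence relation.
\end{definition}

Throughout, we identify \(I\times\Lambda\) and finitely generated free groups with \(\NN\) by computable bijections. Points of \(X\) and subsets of free groups are then reals.

\begin{lemma}\label{lem:basic}
The following hold in \(X_A\).
\begin{enumerate-(i)}
\item\label{it:comp} \(A\oplus gx\equiv_T A\oplus x\) for all \(g\in\Gamma\) and \(x\in X\).
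\item\label{it:test} For each \(n\) and almost every \(x\), we have \(w_nx\neq x\) if and only if \(n\in A\).
\item\label{it:gap} The operator \(M\varphi(x)=\frac1{|S|}\sum_{s\in S}\varphi(sx)\) has norm at most \(1/16\) on the space \(L^2_0(X,\mu)\) of functions with mean zero. In particular, \(\Lambda\) acts ergodically.
\end{enumerate-(i)}
\end{lemma}

\begin{proof}
Each \(g\in\Gamma\) permutes \(I\times\Lambda\) in an \(A\)-computable way, which gives \ref{it:comp}. If \(n\notin A\), then \(w_n\) acts trivially. If \(n\in A\), then \(w_n\) has infinitely many cycles of length three on \(I\times\Lambda\), and almost no \(x\) is constant on all of them. This gives \ref{it:test}.

The Walsh functions indexed by the nonempty finite subsets of \(I\times\Lambda\) form an orthonormal basis of \(L^2_0(X,\mu)\). Since \(\Lambda\) is torsion-free and acts freely on \(I\times\Lambda\), it permutes this basis freely. So \(L^2_0(X,\mu)\) is a multiple of the regular representation of \(\Lambda\). On the regular representation of the free group of rank \(m\), the averaging operator has norm \(\sqrt{2m-1}/m\) by Kesten's formula \cite{Kes}. For \(m=512\) this is less than \(1/16\).
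\end{proof}

For a Borel set \(B\subseteq X\), let
\[
B^+=\bigl\{x\in X: sx\in B\text{ for at least }|S|/4\text{ elements }s\in S\bigr\}.
\]
We will use the spectral gap through the following two lemmas.

\begin{lemma}\label{lem:shrink}
If \(\mu(B)\leq 1/8\), then \(\mu(B^+)\leq\mu(B)/4\).
\end{lemma}

\begin{proof}
The function \(\varphi=1_B-\mu(B)\) has mean zero and \(\|\varphi\|_2^2\leq\mu(B)\). On \(B^+\) we have \(M\varphi\geq 1/4-1/8=1/8\). Therefore
\[
\mu(B^+)\leq 64\,\|M\varphi\|_2^2\leq\tfrac{64}{256}\,\mu(B).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:core}
If \(D\subseteq X\) is Borel and \(\mu(D)\leq1/32\), then there is a Borel set \(K\supseteq D\) with \(K^+\subseteq K\) and \(\mu(K)\leq 1/16\).
\end{lemma}

\begin{proof}
Put \(K_0=D\) and \(K_{i+1}=D\cup K_i^+\). The operation \(B\mapsto B^+\) is monotone, so the sets \(K_i\) increase. If \(\mu(K_i)\leq1/16\), then Lemma~\ref{lem:shrink} gives \(\mu(K_{i+1})\leq 1/32+1/64\leq 1/16\). Thus \(K=\bigcup_iK_i\) has measure at most \(1/16\). As \(S\) is finite, \(K^+=\bigcup_iK_i^+\subseteq K\).
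\end{proof}

\section{Some decoding results}\label{sec:decode}

The purpose of this section is to prove the following.

\begin{proposition}\label{prop:decode}
Let \(A\subseteq\NN\), and let \(f\) be a countable-to-one Borel map from an invariant conull Borel subset of \(X_A\) to \(2^\NN\). Suppose that \(f(gx)\equiv_Tf(x)\) for all \(g\in\Gamma\) and all \(x\) in the domain of \(f\). Then \(A\) is computably enumerable in \(f(x)\) for almost every \(x\).
\end{proposition}

Fix such \(A\) and \(f\). All subsets of \(X\) in the proof are taken inside the domain of \(f\). By the Lusin--Novikov theorem \cite[18.10]{Kec}, this domain is partitioned into Borel sets \(Z_k\), \(k\in\NN\), on each of which \(f\) is injective. Prefixing \(f(x)\) with the string \(0^k1\) for \(x\in Z_k\) does not change its degree. We may therefore assume that \(f\) is injective.

Our Turing functionals have outputs in \(\{0,1\}\) and may be partial. The equation \(\Phi(y)=y'\) means that \(\Phi(y)\) is total and equal to \(y'\); we write \(\Phi(y)\neq y'\) for its negation. The composition \(\Phi\circ\Psi\) runs \(\Phi\) and answers its oracle queries by running \(\Psi\). Given functionals \(\Theta_s\) for \(s\in S\), the functional \(\Maj_{s}\Theta_s\) acts as follows on oracle \(y\) and input \(k\). It runs all the computations \(\Theta_s(y)(k)\) in parallel, and outputs a value as soon as more than half of them have returned that value. Thus
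\begin{equation}\label{eq:maj}
\Theta_s(y)=y'\text{ for more than half of the }s\in S\implies(\Maj_s\Theta_s)(y)=y',
\end{equation}
whatever the remaining functionals do. Indices for compositions and majorities can be computed from indices for their constituents.

\begin{lemma}\label{lem:approx}
For all \(g\in\Gamma\) and \(\eta>0\), there is a Turing functional \(\Phi\) such that \(\mu\{x:\Phi(f(x))\neq f(gx)\}<\eta\).
\end{lemma}

\begin{proof}
Let \((\Xi_e)_{e\in\NN}\) list the Turing functionals, and let \(e(x)\) be the least \(e\) with \(\Xi_e(f(x))=f(gx)\). Since \(f\) is injective, the sets \(Y_e=\{f(x):e(x)=e\}\) are Borel and pairwise disjoint. Their union is conull for \(f_*\mu\). Choose \(k\in\NN\) and compact sets \(L_e\subseteq Y_e\), for \(e\leq k\), whose union has \(f_*\mu\)-measure greater than \(1-\eta\). Separate these by pairwise disjoint clopen sets \(V_e\supseteq L_e\). Let \(\Phi\) read enough of its oracle to find the set \(V_e\) containing it, if there is one, and then run \(\Xi_e\). Then \(\Phi(f(x))=f(gx)\) whenever \(f(x)\in\bigcup_{e\leq k}L_e\).
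\end{proof}

Let \(\Sigma=\{p^{\pm1},q^{\pm1},r^{\pm1}\}\) and \(\varepsilon=1/32\). By Lemma~\ref{lem:approx} and the invariance of \(\mu\), we can fix functionals \(\Phi_g\), for \(g\in\Sigma\cup S\), and a Borel set \(D\) with \(\mu(D)\leq\varepsilon\), such that
\begin{equation}\label{eq:good}
\Phi_g(f(x))=f(gx)\quad\text{and}\quad\Phi_{g^{-1}}(f(gx))=f(x)
\end{equation}
for all \(x\notin D\) and \(g\in\Sigma\cup S\). These finitely many functionals are the only non-uniform information that the decoding will use. We first show that they implement all of \(\FF_3\), with an error bound that does not depend on word length.

\begin{lemma}\label{lem:words}
There is a computable assignment of Turing functionals \(\Psi_\gamma\) to words \(\gamma\) in the alphabet \(\Sigma\) such that each set
\[
N_\gamma=\{x:\Psi_\gamma(f(x))\neq f(\gamma x)\}
\]
has measure at most \(3\varepsilon\).
\end{lemma}

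\begin{proof}
Assign the identity functional to the empty word. For \(g\in\Sigma\), define recursively
\[
\Psi_{g\gamma}=\Maj_{s\in S}\bigl(\Phi_{s^{-1}}\circ\Phi_g\circ\Psi_\gamma\circ\Phi_s\bigr).
\]
Assume that \(\mu(N_\gamma)\leq3\varepsilon\), and put \(B=N_\gamma\cup\gamma^{-1}D\). Then \(\mu(B)\leq4\varepsilon=1/8\), so \(\mu(B^+)\leq\varepsilon\) by Lemma~\ref{lem:shrink}.

Suppose that \(x\notin D\), that \(g\gamma x\notin D\), and that \(s\in S\) satisfies \(sx\notin B\). The four functionals in the \(s\)-th branch then act as follows:
\[
f(x)\xmapsto{\ \Phi_s\ }f(sx)\xmapsto{\ \Psi_\gamma\ }f(\gamma sx)\xmapsto{\ \Phi_g\ }f(g\gamma sx)=f(sg\gamma x)\xmapsto{\ \Phi_{s^{-1}}\ }f(g\gamma x).
\]
Here the first step uses \(x\notin D\), the second uses \(sx\notin N_\gamma\), and the third uses \(\gamma sx\notin D\). The equality holds because \(\Lambda\) commutes with \(\FF_3\). The last step is the second equation of \eqref{eq:good} at the point \(g\gamma x\).

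If in addition \(x\notin B^+\), then \(sx\notin B\) for more than three quarters of the \(s\in S\). So \(\Psi_{g\gamma}(f(x))=f(g\gamma x)\) by \eqref{eq:maj}. We conclude that
\[
N_{g\gamma}\subseteq D\cup(g\gamma)^{-1}D\cup B^+,
\]
and the right-hand side has measure at most \(3\varepsilon\).
\end{proof}

Applied to \(w_n\), the lemma lets \(f(x)\) test whether \(n\in A\) with a small probability of error. The set on which the test errs depends on \(n\), however, and we need a single \(x\) that works for all large \(n\). A second round of voting achieves this.

\begin{proof}[Proof of Proposition~\ref{prop:decode}]
Let \(U\subseteq2^\NN\) be effectively open, given by a computably enumerable set of strings, and let \(\Phi\) be a Turing functional. Write \(\Phi^{-1}[U]\) for the set of \(y\) such that \(\Phi(y)\) converges on an initial segment of \(\NN\) and produces one of those strings there. This set is effectively open, uniformly in indices for \(\Phi\) and \(U\). When \(\Phi(y)\) is total, \(y\in\Phi^{-1}[U]\) if and only if \(\Phi(y)\in U\). Define
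\begin{align*}
U_{n,0}&=\{y:\text{for some }k,\ \Psi_{w_n}(y)(k)\text{ converges to }1-y(k)\},\\
U_{n,j+1}&=\{y: y\in\Phi_s^{-1}[U_{n,j}]\text{ for more than half of the }s\in S\}.
\end{align*}
These sets are effectively open, uniformly in \(n\) and \(j\). Let \(B_{n,j}\) be the set of \(x\) for which exactly one of the statements \(f(x)\in U_{n,j}\) and \(n\in A\) is true.

For \(x\notin N_{w_n}\), we have \(f(x)\in U_{n,0}\) if and only if \(f(w_nx)\neq f(x)\). By injectivity of \(f\), this is equivalent to \(w_nx\neq x\). Lemma~\ref{lem:basic}\ref{it:test} and Lemma~\ref{lem:words} now give \(\mu(B_{n,0})\leq3\varepsilon\).

Let \(K\supseteq D\) be as in Lemma~\ref{lem:core}. Note that \(K\) does not depend on \(n\). We claim that
\begin{equation}\label{eq:contract}
B_{n,j+1}\setminus K\subseteq(B_{n,j}\setminus K)^+.
\end{equation}
Take \(x\in B_{n,j+1}\setminus K\). Since \(x\notin D\), we have \(\Phi_s(f(x))=f(sx)\) for every \(s\in S\). Hence \(f(x)\in U_{n,j+1}\) if and only if \(f(sx)\in U_{n,j}\) for more than half of the \(s\in S\). This vote gives the wrong answer about \(n\), so \(sx\in B_{n,j}\) for at least \(|S|/2\) elements \(s\). Since \(x\notin K^+\), we have \(sx\in K\) for fewer than \(|S|/4\) elements \(s\). This leaves more than \(|S|/4\) elements \(s\) with \(sx\in B_{n,j}\setminus K\), which proves \eqref{eq:contract}.

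By \eqref{eq:contract}, Lemma~\ref{lem:shrink} and induction on \(j\),
\[
\mu(B_{n,j}\setminus K)\leq 3\varepsilon\cdot4^{-j}.
\]
Take \(j=n\). By the Borel--Cantelli lemma, almost every \(x\notin K\) lies in only finitely many of the sets \(B_{n,n}\). For such an \(x\), the set \(A\) differs by finitely many elements from \(\{n:f(x)\in U_{n,n}\}\), and the latter is computably enumerable in \(f(x)\).

We have shown that the Borel set of those \(x\) for which \(A\) is computably enumerable in \(f(x)\) has measure at least \(15/16\). This set is \(\Lambda\)-invariant, because the degree of \(f(x)\) is. It is therefore conull, by Lemma~\ref{lem:basic}\ref{it:gap}.
\end{proof}

For a real \(a\), put
\[
A(a)=\{2n:a(n)=1\}\cup\{2n+1:a(n)=0\}.
\]
Then \(A(a)\equiv_Ta\), and \(A(a)\) is computably enumerable in \(y\) if and only if \(a\leq_Ty\). Proposition~\ref{prop:decode} thus has the following consequence.

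\begin{corollary}\label{cor:cone}
If \(f\) is a weak reduction from \(R_{A(a)}\) to \(\equiv_T\), then \(f(x)\geq_Ta\) for almost every \(x\).
\end{corollary}

\section{Universality on conull sets and on cones}\label{sec:proofs}

We begin with Thomas's question. We use the universality of \(E(\FF_2,2)\), together with the fact that any two points of \(2^{\FF_2}\) in the same orbit are Turing equivalent.

\begin{proof}[Proof of Theorem~\ref{thm:conull}]
Let \(h\colon Y\to2^{\FF_2}\) be a reduction from \(E\) to \(E(\FF_2,2)\). Then \(h\) is a weak reduction from \(E\) to \(\equiv_T\). The set
\[
\{(a,y)\in2^\NN\times Y:a\leq_Th(y)\}
\]
is Borel, and each \(y\) is paired with only countably many \(a\). Apply Fubini's theorem to the product of the uniform measure on \(2^\NN\) with \(\nu\). We obtain a real \(a\) such that
\begin{equation}\label{eq:C}
C=\{y\in Y:a\not\leq_Th(y)\}
\end{equation}
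has \(\nu\)-measure one. The set \(C\) is Borel and \(E\)-invariant.

If \(f\) were a weak reduction from \(R_{A(a)}\) to \(E{\restriction}C\), then \(h\circ f\) would be a weak reduction from \(R_{A(a)}\) to \(\equiv_T\), none of whose values computes \(a\). This contradicts Corollary~\ref{cor:cone}. Hence \(E{\restriction}C\) is not weakly universal.
\end{proof}

The other two theorems need Borel determinacy \cite{Mar75}. A set of reals is \emph{cofinal} if it meets every cone, and \emph{Turing invariant} if it is a union of degrees. The next lemma is due to Martin \cite{Mar68}; we include the short proof of the form we need.

\begin{lemma}\label{lem:det}
Every cofinal Borel set \(P\subseteq2^\NN\) has a closed cofinal subset. If \(P\) is also Turing invariant, then it contains a cone.
\end{lemma}

\begin{proof}
Two players alternately play bits, the first producing a real \(w\) and the second a real \(y\). The first player wins if \(w\in P\) and \(y\leq_Tw\). Any strategy \(\tau\) for the second player is defeated by playing some \(w\in P\) with \(w\geq_T\tau\). By Borel determinacy, the first player has a winning strategy \(\sigma\). Let \(\sigma(y)\) be its response to \(y\). The range of the continuous map \(y\mapsto\sigma(y)\) is closed, cofinal and contained in \(P\). Moreover, \(\sigma(y)\equiv_Ty\) whenever \(y\geq_T\sigma\), which gives the second statement.
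\end{proof}

\begin{proposition}\label{prop:cofinal}
Let \(f\colon2^\NN\to2^\NN\) be Borel, Turing invariant and countable-to-one on the cone above \(b\). Then:
\begin{enumerate-(i)}
\item\label{it:ae} for every real \(z\), we have \(f(b\oplus z\oplus x)\geq_Tz\) for almost every \(x\in X\);
\item\label{it:cone} for every real \(a\), we have \(f(w)\geq_Ta\) on a cone.
\end{enumerate-(i)}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}\ref{it:comp}, the map \(x\mapsto f(b\oplus z\oplus x)\) is a weak reduction from \(R_{A(z)}\) to \(\equiv_T\). So \ref{it:ae} follows from Corollary~\ref{cor:cone}. Applying \ref{it:ae} to all \(z\geq_Ta\) shows that the Turing invariant Borel set \(\{w:f(w)\geq_Ta\}\) is cofinal. It contains a cone by Lemma~\ref{lem:det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
On the Borel set
\[
Z=\{(a,y)\in2^\NN\times2^{\FF_2}:a\not\leq_Ty\},
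\]
let \((a,y)\mathbin{F}(a',y')\) hold if and only if \(a=a'\) and \(y,y'\) lie in the same \(\FF_2\)-orbit. This is a countable Borel equivalence relation. Given \(E\) and \(\nu\), choose \(h\), \(a\) and \(C\) as in \eqref{eq:C}. Then \(y\mapsto(a,h(y))\) is a reduction from \(E{\restriction}C\) to \(F\). Hence \(F\) is measure universal.

Suppose that \(w\mapsto(\alpha(w),f(w))\) is a weak reduction from \(\equiv_T\) to \(F\). The real \(\alpha(w)\) depends only on the degree of \(w\). By Lemma~\ref{lem:det}, each bit of \(\alpha\) is constant on a cone. A countable intersection of cones contains a cone, so \(\alpha\) takes a constant value \(a\) on some cone. The Turing invariant function \(f\) is countable-to-one on this cone, and none of its values there computes \(a\). This contradicts Proposition~\ref{prop:cofinal}\ref{it:cone}.
\end{proof}

The passage from Proposition~\ref{prop:cofinal} to Theorem~\ref{thm:martin} adapts an argument of Lutz and Siskind \cite{LS}. Part~\ref{it:ae} of the proposition supplies a Borel choice function, which keeps the argument within Borel determinacy.

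\begin{proof}[Proof of Theorem~\ref{thm:martin}]
Suppose that \(f(w)\geq_Tw\) on a cone. Since a real computes only countably many reals, \(f\) is countable-to-one on that cone.

Conversely, suppose that \(f\) is countable-to-one on the cone above \(b\). By Proposition~\ref{prop:cofinal}\ref{it:ae}, every section over \(z\) of the Borel set
\[
\{(z,x):f(b\oplus z\oplus x)\geq_Tz\}
\]
is conull. Borel sets whose sections have positive measure admit Borel uniformizations \cite[18.7]{Kec}. So there is a Borel map \(\xi\colon2^\NN\to X\) with \(f(b\oplus z\oplus\xi(z))\geq_Tz\) for every \(z\). The set
\[
P=\{b\oplus z\oplus\xi(z):z\in2^\NN\}
\]
is Borel and cofinal. By Lemma~\ref{lem:det}, there is a tree \(T\subseteq2^{<\NN}\) whose set of branches \([T]\) is a cofinal subset of \(P\).

Let \(w=b\oplus z\oplus\xi(z)\) belong to \([T]\). It is the only branch of \(T\) with middle component \(z\). Thus \(\{w\}\) is a \(\Pi^0_1(T\oplus z)\) subset of \(2^\NN\), and compactness gives \(w\leq_TT\oplus z\). By Proposition~\ref{prop:cofinal}\ref{it:cone}, there is a cone on which \(f(w)\geq_TT\). For every \(w\in[T]\) in that cone,
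\[
f(w)\geq_TT\oplus z\geq_Tw.
\]
It follows that the Turing invariant Borel set \(\{w:f(w)\geq_Tw\}\) is cofinal. By Lemma~\ref{lem:det}, it contains a cone.
\end{proof}

\begin{remark}
Under \(\mathrm{ZF}+\mathrm{DC}+\mathrm{AD}\), Theorem~\ref{thm:martin} holds for all Turing invariant functions. In that theory Lemma~\ref{lem:det} applies to every set of reals. Every function from \(X\) to \(2^\NN\) is measurable, hence Borel on an invariant conull Borel set, so Proposition~\ref{prop:decode} applies as well. We obtain Proposition~\ref{prop:cofinal}\ref{it:cone} for every Turing invariant \(f\) that is countable-to-one on a cone. Lutz and Siskind \cite{LS} prove, in the same theory, that a Turing invariant function with this property satisfies \(f(w)\geq_Tw\) on a cone.
\end{remark}

We can now locate the universality of \(\Elo(\FF_n)\) among the Turing degrees. A left-ordering of \(\FF_n\) is identified with its set of positive elements, and so with a real. Conjugation does not change the degree of this real.

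\begin{corollary}
Let \(P\subseteq2^\NN\) be a Turing invariant Borel set, and let \(n\geq2\). The following are equivalent:
\begin{enumerate-(i)}
\item\label{c:1} \(P\) contains a cone;
\item\label{c:2} the restriction of \(\equiv_T\) to \(P\) is weakly universal;
\item\label{c:3} the restriction of \(\Elo(\FF_n)\) to the left-orderings in \(P\) is universal.
\end{enumerate-(i)}
\end{corollary}

\begin{proof}
The inclusion map is a weak reduction from the relation in \ref{c:3} to the relation in \ref{c:2}. So \ref{c:3} implies \ref{c:2}.

If \ref{c:1} fails, then the complement of \(P\) is cofinal. By Lemma~\ref{lem:det}, it contains the cone above some \(a\). By Corollary~\ref{cor:cone}, there is no weak reduction from \(R_{A(a)}\) to the restriction of \(\equiv_T\) to \(P\). So \ref{c:2} implies \ref{c:1}.

Finally, assume \ref{c:1}. Then the complement of \(P\) contains no cone. By the two implications just proved, \(\Elo(\FF_n)\) is not universal on the left-orderings outside \(P\). Now \(\Elo(\FF_n)\) is universal \cite[Theorem~1.2]{CC}, and if the space of a universal relation is split into two invariant Borel sets, then the relation is universal on one of them \cite[Theorem~3.1]{MSS}. This gives \ref{c:3}.
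\end{proof}

We have not proved the first part of Martin's conjecture for all Borel functions. Our decoding relies on injectivity, already in Lemma~\ref{lem:approx}, and says nothing about functions that are not countable-to-one on any cone. By Theorem~\ref{thm:martin}, what remains is exactly the following problem, in which no comparison between \(f(w)\) and \(w\) appears.

\begin{problem}
Show that every Borel Turing invariant function either has constant degree on a cone or is countable-to-one on a cone.
\end{problem}

\end{document}
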